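# KPZ universality for nonlinear stochastic heat equations, and its breakdown at growth exponent 5/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_t u=\frac12\partial_x^2u+\sigma(u)\xi$ on $\mathbb R$, where $\xi$ is space-time white noise and $\sigma$ is a fixed Lipschitz function that vanishes linearly at $0$. If $|\sigma(z)|$ grows at least like $z^\gamma$ for some $\gamma>5/6$, we prove that $\log u$ has $t^{1/3}$ Tracy–Widom fluctuations and converges to the KPZ fixed point. The exponent $5/6$ is sharp. When $|\sigma(z)|\asymp z^\gamma$ at infinity with $0\le\gamma\le5/6$, we find the exact order of the fluctuations and show that no Tracy–Widom limit exists. We also prove that the valleys of intermittent equations are exponentially deep and exponentially long.

## 1. Introduction

Let $u$ be the Itô–Walsh solution of
$$\partial_t u=\tfrac12\partial_x^2u+\sigma(u)\,\xi,\qquad t>0,\ x\in\mathbb R, \tag{1}$$
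with nonrandom, bounded, nonnegative initial function $u_0$. Throughout, $\sigma$ is Lipschitz and $\sigma(0)=0$.

Khoshnevisan, Kim and Xiao [KKX] showed that the tall peaks of $u$ are multifractal whenever $|\sigma(z)|\ge c|z|$. They showed the same for additive noise, which lies in a different universality class from the parabolic Anderson model $\sigma(z)=z$. So multifractality does not identify the universality class of (1). This paper determines when (1) is in the Kardar–Parisi–Zhang (KPZ) class.

### Previous results

For $\sigma(z)=z$, the function $\log u$ solves the KPZ equation. Tracy–Widom fluctuations were obtained by Amir–Corwin–Quastel [ACQ] and Sasamoto–Spohn [SS]. Convergence to the KPZ fixed point is due to Quastel–Sarkar [QS], Virág [V] and Wu [W]. These results rest on exact solvability. Weak universality theorems such as [HQ] treat other equations, but with a parameter that is sent to zero.

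Much less was known for a fixed nonlinear $\sigma$ on $\mathbb R$. Under the condition $|\sigma(z)|\ge c|z|$ the solution is intermittent [FK], and it was predicted to decay exponentially in time [CJK]. The best bounds we know of are stretched exponential. Building on [CCKK], Khoshnevisan, Kim and Mueller [KKM1] proved for $u_0\equiv1$ that eventually
$$u(t,x)\le e^{-ct^{1/3}}\quad\text{for all }|x|\le e^{ct^{1/3}}.$$
For sublinear $\sigma$, Chen and Xia [CX] obtained moment bounds and spatial asymptotics. To our knowledge, the order of the long-time fluctuations of $\log u(t,x)$ was not known for nonlinear $\sigma$ on the line.

On the torus, Khoshnevisan, Kim and Mueller [KKM2] proved that dissipative nonlinear equations are approximated by the parabolic Anderson model. We share their basic idea that a small solution sees only $\sigma'(0)$. On the line, however, the solution started from $u_0\equiv1$ is never uniformly small, and the outcome depends on how rare its large values are.

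### Results

We use the following hypotheses, for $z\ge0$ and $\gamma\in[0,1]$.

- **(H)** $\sigma(z)=z+O(z^{1+\alpha})$ as $z\downarrow0$, for some $\alpha>0$.
- **(Low$_\gamma$)** $|\sigma(z)|\ge c\min(z,z^\gamma)$.
- **(Up$_\gamma$)** $|\sigma(z)|\le Cz^\gamma$.

Any slope $\sigma'(0)=\beta\ne0$ reduces to $\beta=1$ on passing to $u(t/\beta^4,x/\beta^2)$. Condition (Low$_1$) is the intermittency condition of [KKX], and it implies every (Low$_\gamma$). For $\gamma<1$ put
$$\nu=\frac1{4(1-\gamma)},\qquad \kappa=\nu+\frac12 .$$
Note that $\gamma>5/6$ exactly when $2/(3\kappa)<1/3$.

**Theorem 1 (universality).** *Assume (H) and (Low$_\gamma$) for some $\gamma\in(5/6,1)$. Let $v$ solve $\partial_tv=\frac12\partial_x^2v+v\xi$ with the same noise and initial function as $u$. Fix $K\ge1$ and $\theta>2/(3\kappa)$. Then*
$$\mathbb P\big(|\log u(t,x)-\log v(t,x)|>t^\theta\big)\to0\qquad(t\to\infty),$$
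*uniformly over $|x|\le Kt^{2/3}$ and over initial functions satisfying*
$$0\le u_0\le K,\qquad \int_{|y|\le Kt^{2/3}}u_0(y)\,dy\ge e^{-Kt^{1/3}}.$$

Under (H) and (Low$_1$), every $\theta>0$ is allowed.

**Corollary 2.** *Under the hypotheses of Theorem 1, the following limits hold in law.*

1. *If $u_0\equiv1$, then $2t^{-1/3}(\log u(t,0)+t/24)$ converges to the GOE Tracy–Widom law.*
2. *If $u_0$ has compact support and $\int u_0>0$, then $(t/2)^{-1/3}(\log u(t,0)+t/24)$ converges to the GUE Tracy–Widom law.*
3. *Let $f\le0$ be continuous and let $\log u_0(2^{1/3}N^{2/3}y)=(N/2)^{1/3}f(y)$. As $N\to\infty$, the field*
$$(N/2)^{-1/3}\big(\log u(Ns,2^{1/3}N^{2/3}y)+Ns/24\big),\qquad s>0,\ y\in\mathbb R,$$
*converges in finite-dimensional distributions to the KPZ fixed point started from $f$.*

**Theorem 3 (breakdown).** *Assume (H), (Low$_\gamma$) and (Up$_\gamma$). Let $u_0\equiv1$ and $h(t)=\log u(t,0)$.*

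*(a) If $1/2<\gamma\le5/6$, then $(h(t)+t/24)/t^{2-2\gamma}$ is tight as $t\to\infty$. Every subsequential limit $Y$ satisfies*
$$cy^{-\nu}\le\mathbb P(Y>y)\le Cy^{-\nu}\qquad(y\ge1).$$
*If $\gamma<5/6$, then also $Y>0$ almost surely.*

*(b) If $0\le\gamma\le1/2$, then $-h(t)/t^\kappa$ is tight as $t\to\infty$. Every subsequential limit $Y$ satisfies*
$$cy\le\mathbb P(Y\le y)\le Cy\qquad(0<y\le1).$$

These limits are nondegenerate, and none is an affine image of a Tracy–Widom law. By convergence of types, no centering and scaling of $h(t)$ has a Tracy–Widom limit when $\gamma\le5/6$.

For example, for $\sigma(z)=z(1+z)^{\gamma-1}$ we obtain the following phase diagram.

| Growth exponent | Behaviour of $\log u(t,0)$ |
|---|---|
| $5/6<\gamma\le1$ | $-t/24$ plus Tracy–Widom fluctuations of order $t^{1/3}$ |
| $1/2<\gamma\le5/6$ | $-t/24$ plus heavy-tailed fluctuations of order $t^{2-2\gamma}$ |
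| $0\le\gamma\le1/2$ | negative and random at leading order $t^{(3-2\gamma)/(4-4\gamma)}$ |

For $\gamma<1$ the moments in this example grow only polynomially in time [CX]. So there are equations in the KPZ class that are not intermittent.

The method also sharpens the valley theorem of [KKM1]. This needs no regularity at $0$ beyond the Lipschitz condition.

**Theorem 4 (valleys).** *Assume (Low$_1$). There is $c>0$ such that almost surely, for all large $t$,*
$$\sup_{|x|\le e^{ct}}u(t,x)\le e^{-ct}.$$

For $u_0\equiv1$ both exponential orders are optimal. See Lemma 5(c) for the depth and the introduction of [KKM1] for the length.

We do not identify the limit laws in Theorem 3. Our fluctuation results do not cover $\sigma$ without a derivative at $0$.

### Where 5/6 comes from

The following heuristic is not used in the proofs. An island on which $u$ is still large at time $s$ has width $\sqrt s$. Its height $H$ satisfies $H^\gamma s^{1/4}\approx H$, so $H\approx s^\nu$ and its mass is $s^\kappa$. Since $\mathbb Eu=1$, such islands are a distance $s^\kappa$ apart.

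Between islands, $u$ follows the linear equation and decays at rate $1/24$. An island at distance $R$ that survives until time $s$ therefore shifts $\log u(t,0)$ by about $s/24-R^2/(2t)$. With $R=s^\kappa$ and $\gamma>1/2$, the best shift has order $t^{2-2\gamma}$. This is negligible against $t^{1/3}$ exactly when $\gamma>5/6$.

## 2. Preliminaries

Write $u_s=u(s,\cdot)$ and $\phi(y)=e^{-|y|}$. Let $p_s$ be the heat kernel and $P_s$ the heat semigroup. We write $\langle f,g\rangle=\int fg$, where $g$ may be a measure, and $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm. The $\sigma$-fields $\mathcal F_s$ and $\mathcal G_s$ are generated by the noise before and after time $s$. Constants $c,C$ may depend on $\sigma$, on fixed exponents, and on an upper bound $K$ for $u_0$.

We use the standard theory of (1): existence, uniqueness, continuity, nonnegativity, the strong Markov property, and the comparison principle, which says that ordered initial functions give ordered solutions [M, Sh, CD, CK]. All initial functions below grow at most exponentially.

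### The linear equation

We use three known facts.

**(Z1)** [AJRS]. The linear equation has a positive continuous Green function $Z(s,y;t,x)$, which depends only on the noise in $[s,t]$. It represents solutions by superposition and satisfies the Chapman–Kolmogorov identity. Its law is translation invariant, and as processes,
$$Z(s,y+\lambda s;t,x+\lambda t)\overset d=Z(s,y;t,x)\,e^{-\lambda(x-y)-\lambda^2(t-s)/2}.$$

Put $\bar Z(r)=\int Z(0,y;r,0)\,dy$ and $\bar Z(0)=1$.

**(Z2)** [CG1, CG2]. For $r\ge1$ and $a\ge0$,
$$\mathbb P\big(\log\bar Z(r)+\tfrac r{24}>ar^{1/3}\big)+\mathbb P\big(\log Z(0,0;r,0)+\tfrac r{24}<-ar^{1/3}\big)\le Ce^{-ca}.$$

**(Z3)** [W]; see also [QS, V]. Under the scaling of Corollary 2(3), $\log Z$ converges in law, locally uniformly, to the directed landscape $\mathcal L$. Corollary 2(3) holds for $v$, with limit $\sup_z(f(z)+\mathcal L(0,z;s,y))$. The variable $\mathcal L(0,0;1,0)$ has the GUE law, and $2^{2/3}\sup_z\mathcal L(0,z;1,0)$ has the GOE law [J].

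When a terminal point $(t,x)$ is fixed, we write
$$\psi_s(y)=Z(s,y;t,x),\qquad\psi_t=\delta_x .$$
By (Z1), for every $\lambda\in\mathbb R$,
$$e^{-\lambda^2(t-s)/2}\langle e^{\lambda(\cdot-x)},\psi_s\rangle\overset d=\bar Z(t-s). \tag{2}$$

### Estimates for bounded potentials

Equation (1) is a linear equation with the bounded predictable potential $\sigma(u)/u$, where $0/0=0$. The next lemma therefore applies to $u$, also conditionally on the past.

**Lemma 5.** *Let $V$ be predictable with $|V|\le L$, and let $W\ge0$ solve $\partial_sW=\frac12\partial_y^2W+VW\xi$ with $W_0=f$. The following hold with constants that depend on $V$ only through $L$, and not on $f$.*

*(a) Let $p\ge2$, and let $G$ be predictable with $\|G(s,y)\|_p\le P_sf(y)$. Let $D$ solve $\partial_sD=\frac12\partial_y^2D+(VD+G)\xi$ with $D_0=0$. On any bounded time interval,*
$$\|D(s,y)\|_p+\|W(s,y)\|_p\le C_pP_sf(y).$$

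*(b) For compact $Q\subset(0,\infty)\times\mathbb R$, we have $\mathbb E\sup_QW\le C_Q\langle f,\phi\rangle$.*

*(c) Let $g\ge0$ be a measure with $m=\langle P_Tf,g\rangle\in(0,\infty)$. Then*
$$\mathbb E\langle W_T,g\rangle=m,\qquad\mathbb E\langle W_T,g\rangle^{-2}\le e^{C(1+T)}m^{-2}.$$

*Proof.* For $0<r<s$ and nonnegative measures $f,g$,
$$\int(P_rf)^2(P_{s-r}g)^2\,dy\le\big(r^{-1/2}+(s-r)^{-1/2}\big)\langle P_sf,g\rangle^2. \tag{3}$$
Indeed, for point masses the left side equals $\sqrt{s/(4\pi r(s-r))}\,\langle P_sf,g\rangle^2$. Minkowski's inequality gives the general case.

(a) Use the norm $\sup_{s,y}e^{-\beta s}\|D(s,y)\|_p/P_sf(y)$. By the Burkholder–Davis–Gundy (BDG) inequality and (3) with $g=\delta_y$, stochastic convolution has squared operator norm at most
$$C_p\sup_s\int_0^se^{-2\beta(s-r)}\big(r^{-1/2}+(s-r)^{-1/2}\big)\,dr\le C_p'\beta^{-1/2}.$$
For large $\beta$, Picard iteration converges and gives the bound on $D$. The difference $W-Pf$ solves the same equation with $G=VPf$.

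(b) Choose $\varepsilon,\tau$ with $Q\subset[2\varepsilon,\tau]\times\mathbb R$. By (a), $\|W(s,y)\|_p\le Ce^{|y|}\langle f,\phi\rangle$ for $\varepsilon\le s\le\tau$. Write the mild equation from time $\varepsilon$. BDG and the usual heat kernel increment bounds give
$$\|W(z)-W(z')\|_p\le C\langle f,\phi\rangle|z-z'|^{1/8}$$
on a rectangle containing $Q$. Now apply Kolmogorov's criterion with $p$ large.

(c) We use Mueller's stopping time argument [M]. By successive conditioning, it suffices to treat $T\le1$. The process $M_s=\langle W_s,P_{T-s}g\rangle$ is a continuous martingale with $M_0=m$. By (a) and (3), for any stopping time $\rho\le T$,
$$\mathbb E\big[[M]_{(\rho+\delta)\wedge T}-[M]_\rho\,\big|\,\mathcal F_\rho\big]\le C\sqrt\delta\,M_\rho^2 .$$
By Doob's inequality, the conditional probability that $M$ halves within time $\delta$ after $\rho$ is at most $C\sqrt\delta$.

If $M_T\le4^{-k}m$, then $M$ halves $2k$ times in succession. At least $k$ of these halvings take time at most $1/k$. Hence
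$$\mathbb P(M_T\le4^{-k}m)\le(4C/\sqrt k)^k,$$
which bounds $\mathbb E(M_T/m)^{-2}$. ∎

**Lemma 6.** *Let $r=t-s\ge1$, and let $f$ be a probability density on $[x-R,x+R]$. For $a>0$,*
$$\mathbb P\Big(\log\langle f,\psi_s\rangle<-\frac r{24}-\frac{R^2}{2r}-ar^{1/3}\Big)\le\frac Ca.$$

*Proof.* By Jensen's inequality, $\log\langle f,\psi_s\rangle\ge\langle f,\log\psi_s\rangle$. By (Z1) and (Z2), the negative part of $\log\psi_s(y)+(y-x)^2/(2r)+r/24$ has mean at most $Cr^{1/3}$. Integrate against $f$ and use Markov's inequality. ∎

## 3. Surviving islands are rare

In this section $\gamma<1$ and (Low$_\gamma$) holds. If $\gamma<1/2$, we also assume (Up$_\gamma$). Define the normalized mass at scale $w$ by
$$\mu_w(s,x)=w^{-2\kappa}\int e^{-|y-x|/w}u(s,y)\,dy.$$
Since $\mathbb Eu\le K$,
$$\mathbb E\mu_w(s,x)\le Cw^{-2\nu}. \tag{4}$$

The key lemma says that a small normalized mass is very likely to become much smaller. The use of the quadratic variation of the mass to force decay goes back at least to Mueller and Perkins [MP]; see also [CCKK].

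**Lemma 7.** *Let $w\ge1$, $s+w^2\le s'\le s+2w^2$ and $|x'-x|\le w$. Then*
$$\mathbb E\big[\mu_{w/2}(s',x')^{1/2}\,\big|\,\mathcal F_s\big]\le C\mu_w(s,x)^{1/2}. \tag{5}$$
*For every $\varepsilon>0$ there are $\eta>0$ and $w_*\ge1$ with the following property. If $w\ge w_*$, then (5) holds with $\varepsilon$ in place of $C$ on the event $\{\mu_w(s,x)\le\eta\}$. Under (Low$_1$) one may take $\eta=\infty$.*

*Proof.* Condition on $\mathcal F_s$ and put $U(r,y)=w^{-2\nu}u(s+w^2r,x+wy)$. Then $U$ solves (1) with a new white noise and the coefficient $\sigma_w(z)=w^{1/2-2\nu}\sigma(w^{2\nu}z)$. Since $2\nu(1-\gamma)=1/2$,
$$|\sigma_w(z)|\ge c\min(\sqrt w\,z,z^\gamma). \tag{6}$$
Under (Up$_\gamma$) we also have $|\sigma_w(z)|\le Cz^\gamma$, uniformly in $w$.

Let $a=\mu_w(s,x)=\langle U_0,\phi\rangle$, which we may assume is positive. Set
$$W=U/a,\qquad M_r=\langle W_r,P_{1-r}\phi^2\rangle\quad(0\le r\le1).$$
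For $k=1,2$ and $r\le1$ we have $c\phi^k\le P_r\phi^k\le C\phi^k$. So $M$ is a nonnegative continuous martingale with $M_0\le C$.

We have $\mu_{w/2}(s',x')\le C\langle U_\tau,\phi^2\rangle$, where $\tau=(s'-s)/w^2\in[1,2]$. By conditional Jensen at rescaled time $1$, the left side of (5) is at most $Ca^{1/2}\,\mathbb EM_1^{1/2}$. This proves (5).

For the second assertion, take any sequence of scales and initial functions with $w\to\infty$ and $a\to0$. Since $\mathbb EM_1\le C$, it suffices to prove that $M_1\to0$ in probability along this sequence.

Stopping $M$ at a level $b\ge M_0$ gives $\mathbb P([M]_1>b^2)\le2M_0/b$. So $[M]_1$ is tight. Fix $\ell$ and let $Q=[\frac12,1]\times[-\ell,\ell]$. By (6),
$$[M]_1\ge c_\ell\iint_QW\min\big(wW,\ a^{-1}U^{2\gamma-1}\big). \tag{7}$$
Fix $\delta>0$. On $Q\cap\{W>\delta\}$, the minimum in (7) has a uniform lower bound that tends to infinity in probability:

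- If $\gamma\ge1/2$, it is at least $\min(w\delta,a^{2\gamma-2}\delta^{2\gamma-1})$.
- If $\gamma<1/2$, it is at least $\min(w\delta,a^{-1}(\sup_QU)^{2\gamma-1})$. Here $\sup_QU$ is tight. This follows from Lemma 5(b) applied to $1+U$, whose potential $\sigma_w(U)/(1+U)$ is bounded uniformly in $w$.

Therefore $\iint_QW\mathbf 1_{\{W>\delta\}}\to0$ in probability. Since $\delta$ is arbitrary, $\iint_QW\to0$ in probability. Next,
$$\int_{1/2}^1M_r\,dr\le C\iint_QW+Ce^{-\ell}\int_{1/2}^1\langle W_r,\phi\rangle\,dr,$$
and the last term has mean at most $Ce^{-\ell}$. Since $\ell$ is arbitrary, $\min_rM_r\to0$ in probability. Optional stopping gives
$$\mathbb P(M_1>\delta)\le\mathbb P(\min_rM_r>\delta^2)+\delta,$$
so $M_1\to0$ in probability.

Under (Low$_1$), the minimum in (7) can be replaced by $wW$. No condition on $a$ is then needed. ∎

Put $q_w(s)=\sup_x\mathbb E\mu_w(s,x)^{1/2}$. We have
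$$\mu_w(s,x)\le C\sum_{k\in\mathbb Z}e^{-|k|}\mu_{w/2}(s,x+kw).$$
Since the square root is subadditive,
$$q_w(s)\le C_0\,q_{w/2}(s). \tag{8}$$

**Proof of Theorem 4.** Use the normalization with $\gamma=1/2$. By (8) and Lemma 7 with $\eta=\infty$, there is a fixed $w$ such that $q_w(s+w^2)\le\frac12q_w(s)$ for all $s$. Thus $q_w(s)\le Ce^{-c_1s}$. Lemma 5(b) and conditional Jensen give
$$\mathbb E\Big(\sup_{[n+1,n+2]\times[k,k+1]}u\Big)^{1/2}\le Ce^{-c_1n}.$$
For small $c$, apply Markov's inequality at level $e^{-c(n+2)}$ and sum over $|k|\le e^{c(n+2)}+1$. The resulting bound is summable in $n$, so Borel–Cantelli finishes the proof. ∎

**Proposition 8.** *For every $b>0$ there is $C$ such that, for all $T\ge1$, $R\ge\sqrt T$ and $x\in\mathbb R$,*
$$\mathbb P\Big(\sup_{[T,2T]\times[x-R,x+R]}u>T^{-b}\Big)\le CRT^{-\kappa}.$$

*Proof.* **Step 1: a fractional moment bound.** Apply Lemma 7 with $\varepsilon=4^{-\nu}/(2C_0^2)$. On $\{\mu_w>\eta\}$ we have $\mu_w^{1/2}\le\eta^{-1/2}\mu_w$. So (4) and (8) give, for $w\ge w_*$,
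$$q_w(s+w^2)\le C_0\varepsilon\,q_w(s)+Cw^{-2\nu}\le C_0^2\varepsilon\,q_{w/2}(s)+Cw^{-2\nu}.$$
Hence $\Phi(w)=w^{2\nu}\sup_{s\ge2w^2}q_w(s)$ satisfies $\Phi(w)\le\frac12\Phi(w/2)+C$. By (4), $\Phi$ is bounded on $[\frac12,w_*]$. It follows that
$$q_w(s)\le Cw^{-2\nu}\qquad(w\ge1,\ s\ge2w^2). \tag{9}$$

**Step 2: descent to unit scale.** By a union bound we may take $R=\sqrt T$. We must then prove the bound $CT^{-\nu}$, and we may assume $T$ is large.

Put $b'=b+\nu+2$. Apply Lemma 7 again, now with $\varepsilon=2^{-b'}/8$, to obtain new values of $\eta$ and $w_*$. Let $w_j=2^{-j}\sqrt T/4$, and choose $J$ with $w_*\le w_J<2w_*$.

Let $\Gamma_j=w_j^2\mathbb Z\times w_j\mathbb Z$. The *parent* of $(s',y')\in\Gamma_{j+1}$ is the point $(s,y)\in\Gamma_j$ with
$$s+w_j^2\le s'<s+2w_j^2,\qquad y\le y'<y+w_j.$$
Let $\Lambda_J$ consist of those $z\in\Gamma_J$ for which the box $Q_z=z+[w_J^2,2w_J^2]\times[0,w_J]$ meets $[T,2T]\times[x-R,x+R]$. Let $\Lambda_j$ be the set of parents of points of $\Lambda_{j+1}$. Then $|\Lambda_j|\le C8^j$. All these points have time coordinate at least $T-2\sum_jw_j^2\ge2w_0^2$.

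For $z\in\Lambda_j$, let $A_z$ be the event that each strict ancestor $z_i\in\Lambda_i$ of $z$ satisfies $\mu_{w_i}(z_i)\le\eta$. Times increase along the chain of ancestors. So repeated use of Lemma 7, followed by (9), gives
$$\sum_{z\in\Lambda_j}\mathbb E\big[\mu_{w_j}(z)^{1/2};A_z\big]\le C(8\varepsilon)^jT^{-\nu}=C2^{-jb'}T^{-\nu}. \tag{10}$$

Suppose $\mu_{w_j}(z)>\eta$ for some $j$ and $z\in\Lambda_j$. For the smallest such $j$, the event $A_z$ holds. Markov's inequality and (10), summed over $j$, show that this has probability at most $CT^{-\nu}$.

Otherwise, all the events $A_z$ hold. Since $2^{-J}\le CT^{-1/2}$, Markov's inequality and (10) with $j=J$ then give
$$\mathbb P\big(\mu_{w_J}(z)>T^{-b'}\text{ for some }z\in\Lambda_J\big)\le CT^{-\nu}.$$

Finally, $1\le w_J\le2w_*$, so Lemma 5(b) gives
$$\sum_{z\in\Lambda_J}\mathbb P\Big(\sup_{Q_z}u>T^{-b},\ \mu_{w_J}(z)\le T^{-b'}\Big)\le CT^{3/2}T^{b-b'}\le CT^{-\nu}.\qquad∎$$

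## 4. Linearization

From now on assume (H), and put $A=4/\alpha$. A direct $L^2$ comparison with the linear equation fails, because second moments grow exponentially while typical values decay exponentially. Instead we replace the nonlinear dynamics one unit of time at a time and control the *relative* error of each replacement.

Fix $(t,x)$ with $t$ large, and put
$$X_s=\langle u_s,\psi_s\rangle .$$
This is the value at $(t,x)$ obtained by running (1) until time $s$ and the linear equation afterwards. In particular, $X_t=u(t,x)$.

**Proposition 9.** *Let $1\le T=T_0<\dots<T_J=t$, with each $t-T_j$ an integer. For $j<J$ let $R_j\in[1,\infty]$. Define*
$$E=\big\{u(s,y)\le t^{-A}\text{ whenever }j<J,\ T_j\le s\le T_{j+1},\ |y-x|\le R_j\big\}.$$
*There are random variables $F_j^\pm$, each distributed as $\bar Z(t-T_{j+1})$, such that on $E$, outside an event of probability $C/t$,*
$$|u(t,x)-X_T|\le\tfrac12X_T+t^7\sum_{j<J}e^{-R_j^2/(2(t-T))}(F_j^++F_j^-). \tag{11}$$
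*If every $R_j=\infty$, the sum vanishes and the constants do not depend on the initial function.*

*Proof.* **A barrier.** Put $\lambda_j=R_j/(t-T)$ and
$$B_j(y)=t^3e^{-\lambda_jR_j}\cosh(\lambda_j(y-x)),$$
with $B_j=0$ if $R_j=\infty$. For $k\ge0$ and $|y-x|\ge R_j+k$ we have $B_j(y)\ge\frac12t^3e^{k/t}$.

By Lemma 5(b), the supremum of $u$ over any unit box after time $1$ has mean at most $C$. So, outside an event of probability
$$Ct\sum_{k\ge0}t^{-3}e^{-k/t}\le C/t,$$
we have $u(s,y)\le B_j(y)$ whenever $T_j\le s\le T_{j+1}$ and $|y-x|\ge R_j$. This is the only step that uses the bound on $u_0$. Let $E'$ be the part of $E$ on which these bounds hold. By (H) and the Lipschitz condition, on $E'$,
$$|\sigma(u)-u|\le C_1(t^{-4}u+B_j)\quad\text{on }[T_j,T_{j+1}]\times\mathbb R. \tag{12}$$

**One time step.** Let $n\in T+\mathbb Z$ satisfy $T_j\le n<T_{j+1}$. Let $v^{(n)}$ solve the linear equation from $u_n$ at time $n$. By (Z1),
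$$X_n=\langle v^{(n)}_{n+1},\psi_{n+1}\rangle.$$
Thus $X_{n+1}-X_n=\langle D_{n+1},\psi_{n+1}\rangle$, where $D=u-v^{(n)}$ solves
$$\partial_sD=\tfrac12\partial_y^2D+(D+G)\xi,\qquad D_n=0,\qquad G=\sigma(u)-u.$$

Let $\tilde G$ equal $G$ at the points where the inequality in (12) holds, and $0$ elsewhere. This field is predictable. Let $\tilde D$ solve the same equation with $\tilde G$ in place of $G$.

A stochastic integral vanishes almost surely on any event where its integrand vanishes. By induction, all Picard iterates for $D-\tilde D$ vanish on $E'$. So $D=\tilde D$ on $E'$ during $[n,n+1]$.

Condition on $\mathcal F_n\vee\mathcal G_{n+1}$. This fixes $u_n$ and $\psi_{n+1}$ and leaves the law of the noise in $[n,n+1]$ unchanged. Put
$$m_n=\langle P_1u_n,\psi_{n+1}\rangle,\qquad b_n=\langle P_1B_j,\psi_{n+1}\rangle.$$
Since $B_j\le P_rB_j$, Lemma 5(a) gives the conditional bound
$$\|\tilde G(n+r,y)\|_2\le CP_r(t^{-4}u_n+B_j)(y).$$
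A second use of Lemma 5(a), with Minkowski's inequality, gives
$$\|\langle\tilde D_{n+1},\psi_{n+1}\rangle\|_2\le C(t^{-4}m_n+b_n).$$
Lemma 5(c), applied to $v^{(n)}$, gives $\mathbb P(m_n>tX_n)\le Ct^{-2}$. By Chebyshev's inequality, on $E'$ and outside an event of probability $Ct^{-2}$,
$$|X_{n+1}-X_n|\le t(t^{-4}m_n+b_n)\le t^{-2}X_n+tb_n .$$

**Summation.** There are at most $t$ steps. So on $E'$, outside an event of probability $C/t$, the discrete Gronwall inequality gives
$$|X_t-X_T|\le\tfrac12X_T+2t\sum_nb_n. \tag{13}$$
If $R_j=\infty$, then $b_n=0$. Otherwise define
$$F_j^\pm=e^{-\lambda_j^2(t-T_{j+1})/2}\langle e^{\pm\lambda_j(\cdot-x)},\psi_{T_{j+1}}\rangle,$$
which has the stated law by (2). Then
$$\mathbb E[b_n\mid\mathcal G_{T_{j+1}}]=\langle P_{T_{j+1}-n}B_j,\psi_{T_{j+1}}\rangle=\tfrac12t^3e^{-\lambda_jR_j+\lambda_j^2(t-n)/2}(F_j^++F_j^-).$$
The exponent is at most $-R_j^2/(2(t-T))$. Outside an event of probability $1/t$, every $b_n$ is at most $t^2$ times this conditional mean. Substituting in (13) gives (11). ∎

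**Corollary 10.** *Assume (H) and the hypotheses of Section 3. Fix $\varepsilon>0$. Suppose $t^\varepsilon\le T\le S\le t/2$ and $t-T\in\mathbb Z$. For large $t$,*
$$|u(t,x)-X_T|\le\tfrac12X_T+e^{-t/24-S/3} \tag{14}$$
*outside an event of probability at most*
$$C\sqrt{tS}\,T^{-\kappa}+C\sum_{j\ge0}\exp\Big(-c\,\frac{S+(3/2)^jT}{t^{1/3}}\Big)+\frac Ct. \tag{15}$$

*Proof.* In Proposition 9 take
$$T_{j+1}=\min(t,T_j+\lfloor T_j\rfloor),\qquad R_j^2=2t(S+T_j).$$
For $j<J$ we have $T_{j+1}\le2T_j$ and $T_j\ge(3/2)^jT$. Apply Proposition 8 with $b=A/\varepsilon$. Since $\kappa>1/2$ and $T\le S$,
$$\mathbb P(E^c)\le C\sum_jR_jT_j^{-\kappa}\le C\sqrt{tS}\,T^{-\kappa}.$$
By (Z2), outside an event whose probability is bounded by the second term of (15),
$$F_j^\pm\le\exp\big(-(t-T_{j+1})/24+(S+T_j)/2\big)\quad\text{for all }j.$$
Also $e^{-R_j^2/(2(t-T))}\le e^{-S-T_j}$. The last term of (11) is therefore at most $2t^8e^{-t/24-S/2}$, which gives (14). ∎

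## 5. Proof of universality

**Proof of Theorem 1.** Since $\kappa>2$, we can choose $\varepsilon\in(0,\frac12)$ such that
$$\theta':=\frac{2/3+\varepsilon}\kappa<\min(\theta,\tfrac13).$$
Take $T\in[t^{\theta'},t^{\theta'}+1)$ with $t-T\in\mathbb Z$, and let $S=t^{1/3+\varepsilon}$. Then $\sqrt{tS}\,T^{-\kappa}\le t^{-\varepsilon/2}$. So (14) holds with probability tending to one.

Condition on $\mathcal G_T$. Both $X_T=\langle u_T,\psi_T\rangle$ and $v(t,x)=\langle v_T,\psi_T\rangle$ have conditional mean $m=\langle P_Tu_0,\psi_T\rangle$. By Lemma 5(c) and Markov's inequality, both lie in $[e^{-CT}m,e^Tm]$ with probability tending to one. Hence, with probability tending to one,
$$|\log X_T-\log v(t,x)|\le CT. \tag{16}$$

Apply Lemma 6 with $s=0$ and $R=2Kt^{2/3}$, taking for $f$ the normalized restriction of $u_0$ to $[-Kt^{2/3},Kt^{2/3}]$. With probability tending to one,
$$\log v(t,x)\ge-t/24-t^{1/3+\varepsilon/2}.$$
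Together with (16), this shows that the last term of (14) is at most $X_T/4$. Thus $X_T/4\le u(t,x)\le2X_T$, and
$$|\log u(t,x)-\log v(t,x)|\le CT\le t^\theta.$$
All the estimates are uniform in the stated range of $x$ and $u_0$. ∎

**Proof of Corollary 2.** Theorem 1 with $\theta<1/3$ reduces each statement to the same statement for $v$. Statement 3 is then (Z3), and statement 1 is its case $f=0$. For statement 2, the ratio $v(t,0)/\int u_0$ lies between the minimum and maximum of $Z(0,y;t,0)$ over the support of $u_0$. This support shrinks to $\{0\}$ under the scaling, so the locally uniform convergence in (Z3) applies. ∎

## 6. Proof of the breakdown

Assume the hypotheses of Theorem 3, and take $x=0$. We first show that islands occur as often as Proposition 8 permits. Put
$$I(s,R)=\int_{-R}^Ru(s,y)\,dy.$$

**Lemma 11.** *For $s,R\ge1$,*
$$\mathbb P(I(s,R)\ge R)\ge\frac R{R+Cs^\kappa}.$$

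*Proof.* The law of $u(s,y)$ does not depend on $y$, and its mean is $1$. We claim that
$$\mathbb E\sigma(u(s,0))^2\le C(1+s)^{\nu(2\gamma-1)}=C(1+s)^{\kappa-1}. \tag{17}$$

Suppose $\gamma\ge1/2$, and put $N=\sup_{r\le s}\mathbb Eu(r,0)^2\in[1,\infty)$. For $r\le s$, Hölder's inequality gives
$$\mathbb E\sigma(u(r,0))^2\le C\,\mathbb Eu(r,0)^{2\gamma}\le CN^{2\gamma-1}.$$
The Itô isometry then gives $N\le1+C\sqrt s\,N^{2\gamma-1}$. Hence $N\le C(1+s)^\nu$, and (17) follows.

Suppose $\gamma<1/2$. We may assume $s\ge1$. Hölder's inequality and Proposition 8 give
$$\mathbb E\sigma(u(s,0))^2\le Cs^{-2}+C\,\mathbb P(u(s,0)>1/s)^{1-2\gamma}\le Cs^{-\nu(1-2\gamma)}.$$
This proves (17).

Now $\mathbb EI(s,R)=2R$, and
$$\operatorname{Var}I(s,R)=\int_0^s\mathbb E\sigma(u(r,0))^2\int(P_{s-r}\mathbf 1_{[-R,R]})^2\,dy\,dr\le CRs^\kappa.$$
Cantelli's inequality finishes the proof. ∎

Next we show that an island raises the solution at later times.

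**Lemma 12.** *Let $s,R\ge1$, and let $r=t-s\ge2$ be an integer. For $a\ge1$ and large $t$,*
$$\mathbb P\Big(h(t)\ge-\frac r{24}-\frac{R^2}{2r}-ar^{1/3}-C\log t\Big)\ge\Big(1-\frac Ca-\frac Ct\Big)\frac R{R+Cs^\kappa}.$$

*Proof.* Condition on $\mathcal F_s$, and suppose $I(s,R)\ge R$. Let $f=u_s\mathbf 1_{[-R,R]}/I(s,R)$. Let $\hat u$ solve (1) from time $s$ with $\hat u_s=t^{-A-2}f$. Since $\hat u_s\le u_s$, the comparison principle gives $\hat u\le u$.

The expected total mass of $\hat u$ stays equal to $t^{-A-2}$. Summing Lemma 5(b) over unit boxes gives
$$\mathbb E\sup_{[s+1,t]\times\mathbb R}\hat u\le Ct^{-A-1}.$$
So $\hat u\le t^{-A}$ on this strip, outside an event of probability $C/t$. Apply Proposition 9 to $\hat u$, with $T=s+1$, $J=1$ and $R_0=\infty$. Outside an event of probability $C/t$,
$$u(t,0)\ge\hat u(t,0)\ge\tfrac12\langle\hat u_{s+1},\psi_{s+1}\rangle.$$

Given also $\mathcal G_{s+1}$, both $\langle\hat u_{s+1},\psi_{s+1}\rangle$ and $\langle\hat u_s,\psi_s\rangle$ have mean $m=\langle P_1\hat u_s,\psi_{s+1}\rangle$. By Lemma 5(c), outside an event of probability $C/t$, the first is at least $m/t$ and the second is at most $tm$. Hence
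$$u(t,0)\ge\tfrac12t^{-A-4}\langle f,\psi_s\rangle.$$
Now apply Lemmas 6 and 11. ∎

**Proof of Theorem 3(a).** Put $\chi=2-2\gamma\in[\frac13,1)$, so that $\chi\nu=\frac12$. Let $Y_t=(h(t)+t/24)/t^\chi$.

*Upper bound.* Fix $y\ge1$. Apply Corollary 10 with $S=T\in[yt^\chi,yt^\chi+1)$. The quantity (15) is at most $Cy^{-\nu}+Ce^{-cy}+o(1)$.

The conditional mean $\mathbb E[X_T\mid\mathcal G_T]=\langle1,\psi_T\rangle$ is distributed as $\bar Z(t-T)$. By Markov's inequality and (Z2),
$$X_T\le t\exp\big(-(t-T)/24+T/2\big)$$
outside an event of probability $1/t+Ce^{-cy}$. When this bound and (14) both hold, $h(t)+t/24\le\frac{13}{24}T+\log(3t)$. Therefore
$$\limsup_{t\to\infty}\mathbb P(Y_t>y)\le Cy^{-\nu}. \tag{18}$$

*Lower bound.* Fix $y>0$ and $a\ge1$. Apply Lemma 12 with $s\in[yt^\chi,yt^\chi+1)$ and $R=\sqrt{ts/48}$. For large $t$ we have $r\ge t/2$, so $R^2/(2r)\le s/48$. Also $s^\kappa/R\to\sqrt{48}\,y^\nu$. Thus
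$$\liminf_{t\to\infty}\mathbb P\Big(Y_t\ge\frac y{50}-at^{1/3-\chi}\Big)\ge\frac{1-C/a}{1+Cy^\nu}. \tag{19}$$

Taking $y$ small and $a$ large in (19), and using (18), proves tightness. The upper bound on the tail of $Y$ follows from (18). Taking $a=2C$ and $y$ large in (19) gives the lower bound.

If $\gamma<5/6$, then $t^{1/3-\chi}\to0$. Letting $a\to\infty$ in (19) gives $\mathbb P(Y\ge y/50)\ge(1+Cy^\nu)^{-1}$ for every $y>0$. So $Y>0$ almost surely. ∎

**Proof of Theorem 3(b).** Here $\kappa\in[\frac34,1]$. Let $Y_t=-h(t)/t^\kappa$ and $R=\lceil yt^\kappa\rceil$.

First let $y\le1/4$. Apply Proposition 9 with $T=t-R$, $J=1$ and $R_0=R$. For large $t$ we have $T\ge t/2$ and $R\ge\sqrt T$. So Proposition 8 with $b=A+1$ gives $\mathbb P(E^c)\le Cy$. Since $F_0^\pm=1$, inequality (11) gives
$$u(t,0)\le2X_T+2t^7e^{-R/2}.$$
The conditional mean of $X_T$ given $\mathcal G_T$ is distributed as $\bar Z(R)$. By Markov's inequality and (Z2), the right side is at most $e^{-R/30}$ with probability tending to one. Hence
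$$\limsup_{t\to\infty}\mathbb P(Y_t<y/30)\le Cy. \tag{20}$$

Next apply Lemma 12 with $r=R$ and $a=R^{1/3}$. This is allowed for every $y>0$ if $\kappa<1$, and for $y\le1/2$ if $\kappa=1$. For large $t$ the threshold in that lemma exceeds $-R+1$. Therefore
$$\liminf_{t\to\infty}\mathbb P(Y_t\le y)\ge\frac y{y+C}. \tag{21}$$

If $\kappa<1$, then (20) and (21) give tightness. If $\kappa=1$, tightness follows from (20) and the bound $\mathbb Eu(t,0)^{-2}\le e^{C(1+t)}$ of Lemma 5(c). In both cases, (20) and (21) give the stated bounds on every subsequential limit. ∎
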